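\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\lt}{\mathsf l}
\newcommand{\rt}{\mathsf r}
\newcommand{\ot}{\mathsf o}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title{\bf Finitely presented simple groups that are lattice-ordered.}
\author{Claude}
\date{Autonomous unpublished manuscript}
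\maketitle

\begin{abstract}
We construct finitely presented simple groups that carry a lattice order invariant under multiplication on both sides, and prove an embedding theorem for them:
\medskip

{\bf Theorem:} {\it A finitely generated lattice-ordered group has a decidable representation on a totally ordered set if and only if it is a sublattice subgroup of a lattice-ordered group with soluble word problem whose underlying group is finitely presented and simple.}
\medskip

The proof uses a self-similar group of homeomorphisms of the interval, a counter machine, and the twisted periodicity of Hyde and Lodha.
\end{abstract}

\section{Introduction}

Boone and Higman \cite{BH} showed in 1974 that the finitely generated groups with soluble word problem are those lying in a simple subgroup of a finitely presented group. They asked whether the simple group can itself be finitely presented, and a positive answer has recently been given in \cite{OA}. For lattice-ordered groups ($\ell$-groups), the analogue of the 1974 theorem is due to Glass:

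\begin{theorem}\label{A}
{\rm (Glass \cite{G08})} The word problem of a finitely generated $\ell$-group $G$ is soluble exactly when there are $\ell$-embeddings $G\to H\to K$ with $H$ $\ell$-simple and $K$ finitely presented as an $\ell$-group.
\end{theorem}

Here simplicity and finite presentation belong to different $\ell$-groups. Neither is a statement about the underlying group: an $\ell$-simple $\ell$-group may have many normal subgroups, and a finitely presented $\ell$-group need not be finitely generated as a group. We obtain both properties at once, in their group-theoretic sense.

\begin{theorem}\label{B}
There is a finitely presented infinite simple group that has a lattice order invariant under left and right multiplication.
\end{theorem}

This is impossible for total orders, since a non-trivial finitely generated totally ordered group maps onto $\Z$. For total orders invariant on one side only, the existence of finitely generated simple examples was a problem of Rhemtulla. It was solved by Hyde and Lodha \cite{HL1}, who later found finitely presented examples \cite{HL2}. Every $\ell$-group is right orderable, so Theorem \ref{B} strengthens both existence results. I know of no earlier example of a finitely generated simple group with a lattice order.

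By Holland's theorem \cite{Ho}, every $\ell$-group is an $\ell$-subgroup of the $\ell$-group $A(\Gamma)$ of order automorphisms of some chain $\Gamma$. Call such a representation {\it decidable} if $\Gamma$ is a recursive chain, the $\ell$-group operations and the action are computable, and one can decide whether a given element moves some point of a given closed interval of $\Gamma$ (the ends $\pm\infty$ being allowed). Our main result is:

\begin{theorem}\label{C}
For a finitely generated $\ell$-group $G$, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] $G$ has a decidable representation.
\item[\rm(ii)] $G$ can be $\ell$-embedded in an $\ell$-group with soluble word problem whose underlying group is finitely presented and simple.
\item[\rm(iii)] $G$ can be $\ell$-embedded in a finitely generated $\ell$-simple $\ell$-group with soluble word problem.
\end{enumerate}
\end{theorem}

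\begin{corollary}\label{D}
Each of the following is an $\ell$-subgroup of a lattice-ordered finitely presented simple group: a finitely generated free $\ell$-group; a finitely generated totally ordered or residually ordered $\ell$-group with soluble word problem; a finitely presented $\ell$-simple $\ell$-group.
\end{corollary}

Condition (iii) corresponds to Thompson's form of the Boone--Higman theorem \cite{Th}; for computably left-ordered groups, such an embedding was obtained by Darbinyan and Steenbock \cite{DS}. Two things are not asserted here: that solubility of the word problem alone implies (i), and that the group in (ii) is also finitely presented as an $\ell$-group.

Section 2 contains the background and the proofs of (iii)$\Rightarrow$(i) and Corollary \ref{D}. Section 3 shows how a presentation changes when one new germ is adjoined to a group of homeomorphisms. In Section 4 we construct an $\ell$-group that is finitely generated as a group, and in Section 5 we build a counter machine into it. Section 6 uses the machine to derive its relations from finitely many. The proof is completed in Section 7.
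\medskip

Here is an outline of (i)$\Rightarrow$(ii). We first put $G$ into a group $P_0$ of homeomorphisms of $[0,1]$ which is closed under pointwise joins, is generated as a group by six elements, and contains infinite diagonal copies of itself. Next we adjoin a homeomorphism $c$ that acts on the $n$th of a sequence of intervals through the word printed by a machine up to time $n$. Finitely many relations force the run of the machine, and hence the relators of $P_0$. The lattice operations could now produce infinitely many new elements. To prevent this, $c$ has just one singular point, and the group of germs there is determined exactly. A second homeomorphism of the same kind removes the abelianisation. Finally we repeat the group periodically along the line, with a twist as in \cite{HL2}, so that no centre appears.

Sparse sequences in wreath products go back to B.~H.~and H.~Neumann \cite{NN}, and infinite repetition is used as by Mather \cite{Ma}. Enlarging a group by germs at finitely many points is an idea of Belk, Hyde and Matucci \cite{BHM}. A fixed point argument for programs also plays a part in \cite{OA}.

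\section{Background and notation}

Maps act on the right, $f^g=g^{-1}fg$ and $[f,g]=f^{-1}f^g$. In an $\ell$-group, $g^+=g\vee1$, $|g|=g\vee g^{-1}$, and $f\perp g$ means $|f|\wedge|g|=1$. The word problem of an $\ell$-group refers to terms in the group and lattice operations. Products of chains are ordered lexicographically with the first coordinate dominant, and $+$ denotes concatenation. We take $0\in\N$. See \cite{G81} for ordered permutation groups and \cite{Ro} for recursion theory.

The implication (ii)$\Rightarrow$(iii) is trivial, and the next one is short.

\begin{proof}[Proof of {\rm(iii)$\Rightarrow$(i)}]
Let $H$ be finitely generated and $\ell$-simple, with soluble word problem. We may assume that $H$ is not cyclic. It acts faithfully and primitively on the cosets of a maximal convex $\ell$-subgroup. The completion of this chain is $\R$, and all orbits in $\R$ are dense \cite[Chapter 4]{G81}.

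We compute $a_0\ge a_1\ge\dots>1$, treating in turn each $h\in H$ and each triple $(g,h_1,h_2)$. Let $a$ be the current term. For $h$, replace $a$ by $a\wedge h^+$ unless this is $1$. For a triple, do nothing if $a\perp(h_2h_1^{-1})^+$. Otherwise put $b_k=a\wedge(kh_1^{-1})^+\wedge(h_2k^{-1})^+$, and search for a non-trivial element of one of the forms
\[
b_k\wedge|kgk^{-1}|\qquad\text{or}\qquad a\wedge(h_1fh_2^{-1})^+\quad(f\ge1,\ f\perp g).
\]
Replace $a$ by the element found.

The search succeeds. For suppose that $b_k^{\,k}\perp g$ for all $k$, and take $y\in\supp a$ with $yh_1<yh_2$. By density, each point of $[yh_1,yh_2]$ has the form $y'k$ with $y'\in\supp a$ and $y'h_1<y'k<y'h_2$. So finitely many of the supports of the $b_k^{\,k}$ cover this interval, and a power of the join of these elements serves as $f$.

The elements orthogonal to some $a_n$ form a recursive proper prime subgroup, and $H$ acts faithfully on the chain of its cosets. Suppose that the coset of $h_1$ is below that of $h_2$. Then $g$ moves a point of the closed interval between them if and only if the search ended with an element of the first form. The elements whose support is bounded above (or below) form a proper $\ell$-ideal, so every $g\ne1$ moves a point of every unbounded interval.
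\end{proof}

\begin{proof}[Proof of Corollary \ref{D} from Theorem \ref{C}]
A finitely presented $\ell$-simple $\ell$-group satisfies (iii), by Theorem \ref{A}.

Let $G$ be residually ordered. Starting from any $a_0>1$, the steps for single elements $h$ above give a recursive prime subgroup avoiding $a_0$. It is a union of polars, so it is normal. Concatenate the totally ordered quotients, each infinitely often. An element moves all points of a quotient or none, so the representation is decidable.

For a free $\ell$-group, build the generators as unions of finite partial automorphisms of $\Q$. Given a term and an interval, the finitely many diagrams of Holland and McCleary \cite{HM} decide whether some finite extension makes the term move a point of the interval. If one does, adopt it.
\end{proof}

\subsection{Piecewise groups}

Let $\Omega$ be a recursive chain of {\it letters} in which adjacency is decidable. Assume that it has a least letter $\lt$, a greatest letter $\rt$, an interval $Z_\alpha=\{n_\alpha:n\in\Z\}$ isomorphic to $\Z$, and a further letter $\ot$. Give the letters positive lengths at most $\frac12$ with sum $1$, and lay out closed intervals $[\omega]$ of these lengths along $I=[0,1]$ in order. Let $p_\omega:I\to[\omega]$ be the increasing affine map. For a string $u=\omega_1\dots\omega_n$ put $p_u=p_{\omega_n}\cdots p_{\omega_1}$. Its image is the {\it cone} $[u]$. The {\it copy} of $f\in A(I)$ in $[u]$ is $p_u^{-1}fp_u$, extended by the identity.

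An infinite string is an {\it address} of the point common to the cones of its prefixes. Let $B$ be the set of points with an eventually periodic address. Adding $1$ to every letter from $Z_\alpha$ in an address defines an element $\alpha\in A(I)$.

A {\it side} is a germ of left or of right neighbourhoods of a point. If it lies in cones of every depth, it has an address. Otherwise it is a {\it cut side}. An {\it end side} is one whose address ends in $\lt\lt\lt\dots$ or $\rt\rt\rt\dots$. A {\it junction} is a point with two end sides, and the set $D$ of junctions is dense. A closed interval is {\it standard} if the inward sides at both its ends are end sides.

For $\cX\subseteq A(I)$, a {\it word} is a composite of members of $\cX^{\pm1}$ and maps $p_\omega^{\pm1}$. Let $\cP=\cP(\cX)$ consist of the increasing homeomorphisms between closed intervals that agree with a word on each part of a finite partition with ends in $B$. Put $P=P(\cX)=\cP\cap A(I)$. Members of $\cP(\emptyset)$ are {\it finitary}; their pieces have the form $p_u^{-1}p_v$. If $u\ne v$, such a map has at most one fixed point, which lies in $B$. Hence finitary maps with a common domain have a finitary join and meet.

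We call $P$ a {\it piecewise group} if the members of $\cX^{\pm1}$ preserve $B$ and are finitary on every end side. It is {\it closed} if $f\vee1\in\cP$ for all $f\in\cP$. It is {\it effective} if, moreover, we can evaluate $f$ on $B$, decide whether $f$ is the identity on its domain, and compute $f\vee1$. We write $P[J]$ for the subgroup supported in $J$, and $P_c$ for the subgroup of elements trivial near $0$ and $1$.

\begin{lemma}\label{std}
There is a finitary map between any two standard intervals. If the addresses of the four ends avoid $Z_\alpha$, it can be chosen to commute with $\alpha$.
\end{lemma}

\begin{proof}
Take disjoint cones $[u],[v]$ at the left and right ends of the first interval, and $[u'],[v']$ likewise for the second. On the first interval let $f$ be $p_u^{-1}p_{u'}\wedge p_{u'\ot}$ on $[u]$ and $p_{u'\ot}$ elsewhere. Let $g$ be $p_v^{-1}p_{v'}\vee p_{v'\ot}$ on $[v]$ and $p_{v'\ot}$ elsewhere. Use $f$ to the left of $[u\ot]$, $(f\vee p_{u\ot}^{-1})\wedge g$ on it, and $g$ to its right.
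\end{proof}

We use the following consequences for a piecewise group $P$ without comment. First, $P[J]\cong P$ for standard $J$, and $P$ is transitive on increasing $n$-tuples of junctions. A member of $\cP$ defined near an interval with ends in $D$ agrees there with an element of $P$ that is finitary elsewhere. If standard intervals $J,J'$ overlap, then $P[J]$ and $P[J']$ generate $P[J\cup J']$: the subgroup they generate is transitive on the interior junctions and contains the stabiliser of one in $J\cap J'$. The element
\begin{equation}\label{x}
x=p_\lt^{-1}\wedge p_\rt\ \text{ on }[\lt],\qquad x=p_\rt\ \text{ elsewhere}
\end{equation}
moves every point of $(0,1)$ up, and generates the germ groups at $0$ and at $1$. So if $J$ has ends in $D$, then $P$ is generated by $P[J]$ and two finitary elements depending only on $J$. (For $J=[d,dx^2]$, take $x$ and an element that is trivial near $0$ and agrees with $x$ near $1$.)

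Now suppose that $\alpha$ normalises $\cP$. Define $\zeta\in A(\R)$ by $(n+y)\zeta=n+1+y\alpha$ for $n\in\Z$, $y\in I$. Let $S(P)$ consist of the elements of $A(\R)$ that commute with $\zeta$ and, on bounded intervals, are piecewise composites of integer translations and members of $\cP$. Each $f\in P$ extends uniquely to $\hat f\in S(P)$, and $\hat P$ is the stabiliser of $0$. Fix a finitary $r_0\in S(P)$ with $0<0r_0<1$. Then $\langle\hat P,r_0\rangle$ is transitive on the orbit $\Z\cup(\Z+D)$ of $0$, so it equals $S(P)$. If $P$ is closed, $S(P)$ is an $\ell$-subgroup of $A(\R)$. If $P$ is effective and finitely generated, this $\ell$-group has soluble word problem.

\begin{lemma}\label{simple}
$S(P)$ is generated by the conjugates of $\hat P[J]$, for any $J$ with ends in $D$. Every non-trivial normal subgroup of $S(P)$ contains $S(P)'$. Every non-trivial normal subgroup of $P$ contains $P_c'$.
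\end{lemma}

\begin{proof}
All proper arcs of the circle $\R/\langle\zeta\rangle$ with ends in the orbit of $0$ are equivalent under finitary elements. The subgroups supported over short arcs generate a group that contains $\hat P$ and is transitive on the orbit of $0$. This proves the first assertion.

For $n\ne0$, the map $\alpha^n$ changes the tail $0_\alpha0_\alpha\dots$, so it is not finitary on any cone. Thus $\zeta^n\notin S(P)$, and $S(P)$ acts faithfully on the circle. Any $g\neq 1$ therefore moves some arc off itself. For $a,b$ supported over that arc, $[[a,g],b]=[a^{-1},b]$. Any two short arcs lie in a common proper arc, so the quotient by the normal closure of $g$ is abelian. The argument for $P_c$ is the same.
\end{proof}

\subsection{Relative presentations}

A group $Q$ is {\it finitely presented over} subgroups $H_1,\dots,H_k$ if it is obtained from their free product by adding finitely many generators and relations. This notion is transitive. Applying \cite[Theorem 1]{Br} to the simplex on a $Q$-set gives:

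\begin{lemma}\label{brown}
{\rm (Brown)} Suppose that $Q$ acts transitively on a set, with finitely many orbits on triples and finitely generated two-point stabilisers. Then $Q$ is finitely presented over a point stabiliser.
\end{lemma}

\begin{lemma}\label{factor}
Suppose that $Q$ is finitely presented over finitely generated subgroups $H_i$, and that each inclusion $H_i\to Q$ factors through a finitely presented group $G_i$. Then $Q$ is finitely presented.
\end{lemma}

\begin{proof}
In the relative presentation replace $H_i$ by $G_i$. Equate each generator of $G_i$ to a word in the old generators that represents its image in $Q$. The result is finitely presented, and its natural maps to and from $Q$ are mutually inverse.
\end{proof}

\begin{lemma}\label{comm}
Let $P$ be a piecewise group, $t\in P$, and $J$ a standard interval with $\max J<\min Jt$. For finite $A\subseteq P[J]$, finitely many relations of $P$ imply $[a,b^{t^n}]=1$ for all $a,b\in A$ and $n\ne0$.
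\end{lemma}

\begin{proof}
Take junctions $d<d'$ between $J$ and $Jt$, and $s\in P$ trivial on $[0,d]$ and equal to $t$ on $[d',1]$. Put $A_n=(A\cup\{s\})^{t^n}$. Impose $[A,s]=1$, and $u^s=u^t$ for $u\in A_1\cup A_2$. Suppose the last equation holds on $A_1,\dots,A_{n-1}$, where $n\ge3$. Then each element of $A_n$ is the conjugate by $s^t$ of one of $A_{n-1}$, so it holds on $A_n$. Hence $b^{t^n}=b^{ts^{n-1}}$ for $n\geq 1$, and it remains to impose $[A,A^t]=1$.
\end{proof}

\section{Adjoining a germ.}

Let $P=P(\cX)$ be a finitely generated closed piecewise group. Let $\xi,\eta\in B$ be points whose left sides are cut sides; their right sides are then end sides. Suppose that $c\in A(I)$ satisfies:
\begin{itemize}
\item $\xi c=\eta$, and $c$ belongs to $\cP$ on $[\xi,1]$ and on $[0,d]$ for each junction $d<\xi$;
\item some $s\in P$ fixes $\xi$, moves up all points of an interval $(d,\xi)$, and has $s^c\in P$;
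\item either $\xi=\eta$, or the left sides of $\xi$ and $\eta$ lie in different $\cP$-orbits.
\end{itemize}
Put $\cQ=\cP(\cX\cup\{c\})$ and $Q=P(\cX\cup\{c\})$. Let $M_\xi,M_\eta$ be the groups of left germs of $P$ at $\xi,\eta$, and $E$ that of $Q$ at $\eta$. Then $E$ is a quotient of $M_\eta*\langle c\rangle$ if $\xi=\eta$, and of $M_\eta*M_\xi^{\,c}$ otherwise.

If $E$ is closed under joins, then $Q$ is closed, since closure can be checked on each side. If also $P$ is effective, and joins and identities in $E$ can be computed together with neighbourhoods on which they hold, then $Q$ is effective.

\begin{proposition}\label{germ}
$Q=\langle P,c\rangle$. If $E$ is the quotient of the above free product by finitely many relations, then $Q$ is finitely presented over $P$.
\end{proposition}

\begin{proof}
A side is {\it singular} for $f\in Q$ if $f$ agrees with no member of $\cP$ there. There are finitely many such sides, all of them left sides in the orbits of $\xi$ and $\eta$, and $f\in P$ if there are none. Consider an expression $g_0c^{\pm1}g_1\cdots c^{\pm1}g_m$ with $g_i\in P$. The {\it foot} of an occurrence of $c$ (or $c^{-1}$) is the point carried to $\xi$ (or $\eta$) by the preceding part. Only the left sides of feet can be singular. A {\it cluster} is an expression whose feet coincide.

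By Lemma \ref{std}, germs of $\cP$ on the sides in question extend to elements of $P$. So each singular germ of $f$ is the germ of a cluster, and dividing by this cluster reduces the number of singular sides. Hence $Q=\langle P,c\rangle$. We now impose three finite sets of true relations on $P*\langle c\rangle$.

(1) Let $N_y\le P$ consist of the elements trivial on the left side of $y$. Then $N_\xi$ is generated by the $\langle s\rangle$-conjugates of the finitely generated group $P[0,d]\times P[\xi,1]$, for a junction $d$ close to $\xi$. Equate $g^c$ with its value in $P$, for $g=s$ and for generators $g$ of that group. The same equation follows for all $g\in N_\xi$. In particular $N_\xi^{\,c}=N_\eta$.

(2) Consider $c^{\ep}gc^{\delta}$ with distinct feet. Thus $yg\ne y'$, where $y$ and $y'$ are the singular points of $c^{-\ep}$ and $c^{\delta}$. Removing the second singular side first, we get an equation
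\[
c^{\ep}gc^{\delta}=g_1c^{\delta}g_2c^{\ep}g_3\qquad(g_i\in P)
\]
in $Q$, in which the feet occur in the opposite order. If $yg$ and $yg'$ lie on the same side of $y'$, Lemma \ref{std} gives $n\in N_{y'}$ such that $gn$ and $g'$ agree on the left side of $y$. So $g'\in N_ygN_{y'}$. By (1), all these equations follow from eight of them, which we impose.

(3) Let $P_y$ be the stabiliser of $y$. Let $H$ be $\langle P_\eta,c\rangle$ if $\xi=\eta$, and $\langle P_\eta,P_\xi^{\,c}\rangle$ otherwise. By (1), $N_\eta$ is normal in $H$. Lift each of the finitely many relators of $E$ to $H$. Its value in $Q$ has no singular side and lies in $N_\eta$; equate it with this value. Now $H/N_\eta=E$.

It follows that a cluster with no singular side is equal to an element of $P$. Indeed, up to factors from $P$ it has the form $u$ or $cuc^{-1}$ with $u\in H$. In the first case the germ of $u$ is in $M_\eta$, so $u\in P_\eta$. In the second it is in $M_\xi^{\,c}$, so $u\in P_\xi^{\,c}$.

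Finally, take an expression that is trivial in $Q$. By (2) it is a product of clusters with distinct feet. None of these can be singular, so the product lies in $P$ and is therefore trivial.
\end{proof}

\section{A finitely generated permutation group.}

Let $X$ be a set of six symbols. The {\it data} for this section are a decidable $\ell$-subgroup $K'\le A(\Gamma')$ together with the following.
\begin{enumerate}
\item[(D1)] A decidable $\ell$-subgroup $K\le A(\Gamma)$, normalised by $t\in A(\Gamma)$, such that every element of $Kt^n$ with $n>0$ moves all points up.
\item[(D2)] Rings $\cB\subseteq\cB^+$ of subsets of $\Gamma$, invariant under $K$ and $t$, with $\cB$ an ideal of $\cB^+$. The ring $\cB^+$ is closed under intersection with supports of elements of $K$, and one can decide whether a member meets a given interval.
\item[(D3)] A function $\lambda:\Gamma\to X^{\pm1}\cup\{1\}$ whose fibres over $X^{\pm1}$ lie in $\cB^+$, such that $\{\ga:\lambda(\ga)\ne\lambda(\ga k)\}\in\cB$ for all $k\in K$.
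\end{enumerate}
All the operations implicit here are to be computable. Put
\[
\Omega=\lt+Z_\alpha+\ot+Z_\theta+\ot'+Z_\rho+\ot''+\Gamma+\ot'''+\Gamma'+\rt,
\]
where $Z_\theta$ and $Z_\rho$ are copies of $\Z$. We call $Z_\alpha,Z_\theta,Z_\rho,\Gamma,\Gamma'$ the {\it regions}.

If $p_\omega f=gp_{\omega'}$ with $f,g\in A(I)$, then $g$ is the {\it section} of $f$ at $\omega$. An automorphism of $\Omega$ and a choice of sections determine an element of $A(I)$; sections not mentioned are trivial. The {\it pure} maps are those with trivial sections given by $K$, $K'$ and the shifts $s_\alpha,s_\theta,s_\rho$ of the three copies of $\Z$. Maps that are piecewise words in pure maps are {\it tame}. We use the following notation.
\begin{itemize}
\item For $f\in A(I)$, $\theta(f)$ has section $f$ at $n_\theta$ for all $n\ge0$.
\item For $f\in A(\R)$ commuting with $\zeta$, $\iota(f)$ is $f$ transported to the cones of $Z_\alpha$ by $n+y\mapsto yp_{n_\alpha}$. This identification turns $\zeta$ into $\alpha$, so $\iota(f)$ commutes with $\alpha$.
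\item For such $f$ and $U\in\cB$, the {\it lamp} $f_U$ has section $\iota(f)$ at each letter of $U$.
\item $\tau$ permutes $\Gamma$ by $t$ and has section $\iota(\widehat{\lambda(\ga)})$ at $\ga$.
\end{itemize}
We write $S(\cB)$ for the group generated by the lamps with values in $S$.

\begin{proposition}\label{P0}
There is a recursively enumerable set $R$ of group words in $X$ with the following property. For all data there is an effective closed piecewise group $P$, generated as a group by $X$, such that $\alpha$ normalises $\cP$ and, with $S=S(P)$:
\begin{enumerate}
\item[\rm(a)] $P$ contains $K'$ and $K\,S(\cB)\langle\tau\rangle$. These account for all germs of $\cP$ between sides in the regions $\Gamma',\Gamma$ that lie in no cone $[\omega]$.
\item[\rm(b)] $P_c$ and $S$ are perfect.
\item[\rm(c)] $R$ holds in $P$. Some tuple $\mathbf w$ of words represents the copy of $X$ in a cone, and $r(\mathbf w)\in R$ for every relator $r$ of $P$.
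\end{enumerate}
\end{proposition}

The rest of the section is the proof. It depends on a number $j$, to be chosen at the end.

\subsection{The generators}

Let $J=[0_\rho0_\alpha0_\theta]$. Five members of $X$ are tame: $s_\rho$; the copy $s_1$ of $s_\alpha$ in $[0_\rho]$; the copy $s_2$ of $s_\theta$ in $[0_\rho0_\alpha]$; and two finitary elements that, with $P[J]$, generate any piecewise group $P$. The sixth is $\rho=\phi s_\rho$, where $\phi$ has section
\[
\beta_i=\iota\bigl(\widehat{\theta(v_i)}\bigr)s_\alpha\qquad\text{at the letter }(2^i)_\rho\qquad(i\ge1).
\]
The {\it basic} symbols are $\rho$, $\tau$, $\theta(y)$ for $y\in X$, and $\iota(y)$, $y_U$ for $y\in\hat X\cup\{r_0\}$, $U\in\cB$, together with their inverses. Let $P$ be the piecewise group on the pure maps and the basic symbols.

It remains to specify the $v_i$. Fix a recursive bijection $\langle\ ,\ \rangle$ from $\N\times\{1,\dots,6\}$ to the positive even integers. Let $v_{\langle j',k\rangle}$ be the $k$th member of $X$ if $j'=j$, and $1$ otherwise. For odd $i$ we run through descriptions, each repeated infinitely often, of two kinds of element of $A(I)$: tame ones, and those that agree with a basic symbol on one interval $[b,b']$ with ends in $B$ and are finitary outside it. We let $v_i$ be the element described provided that the addresses of $b,b'$ contain no letter $n_\rho$ with $n\ge2^i$, and the pieces agree at $b$ and $b'$. Otherwise $v_i=1$.

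These definitions refer to one another, so we check that they determine homeomorphisms. Call the basic symbols, the $\beta_i^{\pm1}$, the $\theta(v_i)^{\pm1}$ and their $\langle\alpha\rangle$-conjugates {\it wild}. The definitions give, for each wild $y$ and each letter $\omega$, a rule expressing $p_\omega y$ piecewise, either as a tame map or as $y'p_{\omega'}$ with $y'$ wild. Reading an address letter by letter, we obtain a value in $I$.

On an eventually periodic address this process stops or repeats, so the value is a computable point of $B$. The evaluation at $b,b'$ uses only earlier $v_i$, so the list is well defined. Since the pieces agree, induction on $k$ shows that addresses of points $z\le z'$ have values with $zy\le z'y+2^{-k}$. Thus every rule is monotone. It therefore carries each piece into the corresponding piece for $y^{-1}$, and a second induction shows that the rules for $y$ and $y^{-1}$ are mutually inverse. So they define elements of $A(I)$. The rules are compatible with conjugation by $\alpha$, so $\rho$ commutes with $\alpha$.

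Give $\rho$ {\it height} $0$; the basic $\theta(y),\iota(y)$ height $1$; $\tau$ and $y_U$ height $2$; $\theta(v_i)$ height $3$; and $\beta_i$ height $4$. Inverses and $\alpha$-conjugates have the same heights. In the rules, $y'$ is lower than $y$ unless $y=\rho^{\pm1}$.

A {\it top word} $e$ is a product of pure and wild symbols. Let $N(e)$ be the number of wild ones. Put $\nu(e)=(N(e),h)$, where $h=5$ if $e$ has a pure symbol, and $h$ is the least height occurring otherwise. Give any other word with $N$ wild symbols the measure $(N,6)$, and order the measures lexicographically. Only $\rho^{\pm1}$ has wild sections on $Z_\rho$, and it has none elsewhere. Hence:
\begin{quote}
$(*)$\quad If $N(e)\ge1$ and $e$ is not a word in $\rho^{\pm1}$ alone, the pieces of the sections of $e$ have smaller measure than $e$. A section of $\rho^n$ with $|n|\ge2$ has fewer than $|n|$ wild symbols.
\end{quote}
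On $Z_\alpha$, where $\iota(r_0)$ does not permute the cones, ``pieces of sections'' means the pieces of the maps $p_\omega ep_{\omega'}^{-1}$.

\begin{lemma}\label{nf}
On any side, a word $w$ agrees with $p_u^{-1}ep_v$ for a top word $e$ with $N(e)\le N(w)$. On a cut side we can take $[u]$ to be the smallest cone containing it. On a side with an address we can take $e\in\{1,\rho^{\pm1}\}$, with $e=1$ on an end side. If $w$ fixes a side with an address, then $w^2$ is finitary there.
\end{lemma}

\begin{proof}
Use the rules to move each $p_\omega$ to the right and each $p_\omega^{-1}$ to the left, cancelling $p_\omega p_\omega^{-1}$. The word only grows when a wild symbol disappears, so this terminates. We can lengthen $u$ in the same way, as long as the side lies in a smaller cone.

For a side with an address, take $N(e)$ minimal and keep lengthening $u$. Every wild symbol then has a wild section at every step. By $(*)$ we reach a word in $\rho^{\pm1}$, and $N(e)\le1$. Wild symbols are trivial on $[\lt]$ and $[\rt]$, which settles end sides.

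Suppose that $w$ fixes the side and $N(e)=1$. For a sufficiently long prefix $u$ we have $w^2=p_u^{-1}yy'p_{v'}$, where $y$ and $y'$ both stay wild along the address. By $(*)$ they become mutually inverse at some depth.
\end{proof}

In particular $P$ is a piecewise group.

\begin{lemma}\label{gen}
$P$ is generated by $X$. Moreover, there are words $w_i$ in $X$, computable from $i$ alone, that represent the copies of the $v_i$ in $J$.
\end{lemma}

\begin{proof}
Let $H=\langle v_1,v_2,\dots\rangle$. If a generator of $H$ is restricted to an interval with ends in $D$ and extended by finitary maps, the result is again a generator. So $H$ is closed under this operation, and an element $f\in P$ belongs to $H$ if it agrees with an element of $H$ near each point $z$.

If $z\in D\cup\{0,1\}$, then $f$ is finitary near $z$. Otherwise one side of $z$ is not an end side. The word giving $f$ on that side is defined on both sides, and its germ is that of an element of $H$. Dividing, we may assume that $f$ is trivial on this side. If $z\notin B$, we are done. If $z\in B$, the other side has an address, and there $f=p_u^{-1}ep_v$ with $e\in\{1,\rho^{\pm1}\}$. Then $f$ is finitary near $z$, or $p_ufp_v^{-1}$ has the germ of some $v_i$. Thus $H=P$.

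The element $\psi_i=s_\rho^{2^i}\phi s_\rho^{-2^i}s_1^{-1}$ acts as $\theta(v_i)$ on the cone $[0_\rho0_\alpha]$. Since
\begin{equation}\label{rep}
\theta(v)s_\theta^{-1}\theta(v)^{-1}s_\theta\ \text{ is the copy of $v$ in }[0_\theta],
\end{equation}
we may take $w_i=\psi_is_2^{-1}\psi_i^{-1}s_2$. So $\langle X\rangle$ contains $P[J]$ and equals $P$.
\end{proof}

Consequently $\theta(P)\le P$. Conjugation by $\alpha$ preserves tameness, sends $\theta(y)$ to $\theta(y^\alpha)$, and fixes the other basic symbols. So $\alpha$ normalises $\cP$. As $S=\langle\hat X,r_0\rangle$, the group $P$ contains $\iota(S)$, $S(\cB)$ and all wild symbols. By (D2) and (D3), $\tau$ normalises $K\,S(\cB)$, and (a) follows from Lemma \ref{nf}. Part (b) follows from (\ref{rep}) and Lemma \ref{simple}.

\subsection{The lattice operations}

\begin{lemma}\label{closed}
$P$ is closed and effective, uniformly in $j$.
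\end{lemma}

\begin{proof}
We prove that $w\vee1\in\cP$ by induction on $\nu(w)$. Pure maps are closed under joins, and words in $\rho^{\pm1}$ are comparable with $1$. For any other top word $e$, the induction hypothesis applies to its sections, by $(*)$. We treat the regions separately.

On $Z_\alpha$, $e$ is $\iota(f)$ with $f\in S$. By induction $f\vee1\in S$, and the join is $\iota(f\vee1)$. On $\Gamma'$, $e$ is pure. On the other regions we may assume that the exponent sum of the shift $s_\theta$, $s_\rho$ or $t$ is zero, since otherwise all cones move in one direction.

On $Z_\theta$, apart from finitely many cones, $e$ is $\theta(f)$ for a section $f$, and the join is $\theta(f\vee1)$. On $Z_\rho$, $e$ is a product of translates of $\phi^{\pm1}$. For large $i$ its sections near $2^i$ are $\beta_i^{n_k}$ at $2^i+k$, where the $n_k$ do not depend on $i$ and almost all vanish. As $\beta_i>1$, the join is obtained, apart from finitely many cones, by replacing $n_k$ with $\max(n_k,0)$. The exceptional cones are covered by induction.

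On $\Gamma$, $e$ is the product of an element of $S(\cB)$ and some $k\in K$. It has finitely many sections, each non-trivial one occurring on a member of $\cB$. The join permutes the letters by $k\vee1$. Its section at $\ga$ is $f$, $f\vee1$ or $1$, where $f$ is the section of $e$, according as $k$ moves $\ga$ up, fixes it, or moves it down. By (D2), it lies in $K\,S(\cB)$.

Now let $w$ be any word. By compactness it suffices to work near a point $z$, and we may assume that $zw=z$. On a cut side, $w=p_u^{-1}ep_u$ with $\nu(e)<\nu(w)$. On a side with an address, $w^2$ is finitary. So either $w$ is trivial there, or $z\in B$ and $w$ has no fixed point near $z$ on that side. If $z\notin B$, the same description holds on both sides. Hence $P$ is closed.

Each step of this proof is certified by a finite computation: an application of the rules on an interval with ends in $B$; an inequality $aw\ge b$ or $bw\le a$, which fixes the sign of $w$ on $[a,b]$; or a use of (D1)--(D3) or the decidability of $K'$, together with certificates for the finitely many sections involved. The same induction shows that a word which is the identity on an interval has such a certificate. A word that is not the identity moves a junction. So we can decide identities, and thus express elements of $P$ and $S$ in the generators. A search through certificates then computes joins.
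\end{proof}

Let $W_0,W_1,\dots$ be the recursively enumerable sets of group words in six variables, and put
\[
R=\{r(w_{\langle j',1\rangle},\dots,w_{\langle j',6\rangle}):j'\in\N,\ r\in W_{j'}\}.
\]
This set depends neither on $j$ nor on the data. By Lemma \ref{closed} and Kleene's recursion theorem, there is $j$ for which $W_j$ is the set of relators of the group $P$ built with parameter $j$. For $j'\ne j$ the words $w_{\langle j',k\rangle}$ are trivial in $P$, and for $j'=j$ they represent the copy of $X$ in $J$. This proves (c), and with it Proposition \ref{P0}. \qed

\section{The counter machine.}

We now choose the data.

\subsection{The run}

Take a register machine that runs for ever and prints the words of $R$ one after another. Let it increase an otherwise unused register after each instruction. Following Minsky \cite{Mi}, we store its registers as the exponents of primes in one integer, and simulate it with two counters $(m_1,m_2)$.

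The run falls into {\it phases}. During a phase the state is constant, and a fixed vector is added to the counters at each step. To multiply by $p$, add $(-1,p)$ until $m_1=0$, and then $(1,-1)$ until $m_2=0$. To attempt division by $p$, add $(-p,1)$ until $m_1<p$. Then add $(1,-1)$ if the remainder is zero, and $(p,-1)$ if not, until $m_2=0$. Printing a symbol is done at the first step of a multiplication by $1$.

We add a third counter $h=m_3$, initially $0$, which increases by $1$ at each of these steps. After each complete word there is a {\it reset} phase, in which $m_1,m_2$ are unchanged and $h$ decreases by $1$ at each step until it is $0$.

Let $\sigma_n$ record the state at time $n$ and the counters truncated at a suitable constant $C$. It takes finitely many values. It determines the next state, the increments $\ep_i(n)$ of the counters, and the output $\ell_n\in X^{\pm1}\cup\{1\}$. Put $\ep=\ep_3$ and $g(n)=\ell_0\cdots\ell_{n-1}$. Three properties are immediate.
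\begin{enumerate}
\item[(M1)] If $h(n)=0$, then $g(n)$ is a product of members of $R$. Each member of $R$ is $g(n)^{-1}g(n')$ for two such times.
\item[(M2)] From any time, either forwards or backwards, $h$ falls by $1$ at each step until it reaches $0$.
\item[(M3)] For each $M$ we can compute a time after which every phase has length greater than $M$, and begins with each counter either less than $C$ or greater than $M$.
\end{enumerate}

The {\it type} of a phase consists of the preceding state and the value of $\sigma_n$ at its first moment. Let $Q_q$ be the set of times with state $q$, and $Y_\kappa$ the set of first moments of phases of type $\kappa$. Let $\cT$ be the ring of subsets of $\Z$ generated by the finite sets and the translates of these finitely many sets.

\begin{lemma}\label{time}
Modulo finite sets, each translate of a $Y_\kappa$ is contained in or disjoint from each member of $\cT$, and each member of $\cT$ is obtained from a union of sets $Q_q$ by adding and removing finitely many such translates. The sets $\{n:m_i(n)=a\}$ and $\{n:\sigma_n=\sigma\}$ belong to $\cT$. One can decide whether a member of $\cT$ meets a given interval.
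\end{lemma}

\begin{proof}
By (M3), a late window of given length contains at most one change of phase. This gives the first sentence. A counter that is constant during a phase is $0$ or large there, according to the state. A counter that is not constant can have the value $a$ late in the run only within $a$ steps of a change at which it is less than $C$. This gives the second sentence. The exceptional times have a computable bound. So for the last assertion we need only know which $Y_\kappa$ are finite, and their members. This is a finite amount of information, which we build into the algorithm.
\end{proof}

\subsection{The data}

Let $L$ be the group given by Proposition \ref{P0} when $\Gamma$ and $\Gamma'$ are empty, and let $\Delta$ be its set of junctions. Then $L$ is a decidable $\ell$-subgroup of $A(\Delta)$. Let $x\in L$ be as in (\ref{x}), and let $T=\{\ga_i:i\in\Z\}\subseteq\Delta$ be an orbit, with $\ga_ix=\ga_{i+1}$. Let $x_0$ be the copy of $x$ in a cone inside $(\ga_{-3},\ga_{-2})$ with ends in $\Delta$, and let $d$ be the right end of that cone. In it choose disjoint standard intervals $J_1<J_2<J_3<J_1x_0$, and take $1<e_i\in L[J_i]$. The {\it markers} are the functions
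\[
\mu_i(n)=e_i^{\,x_0^{m_i(n)}}\qquad(n\ge0,\ i=1,2,3).
\]
If $f$ is a function of time, or a constant, write $f|V$ for its restriction to $V$, extended by $1$. Let $\cM$ be the group of functions $\Z\to L$ generated by all $k|V$ and $\mu_i|(V\cap\N)$, for $k\in L$ and $V\in\cT$.

\begin{lemma}\label{marker}
$\cM$ is closed under pointwise joins. The joins are computable, and one can decide whether an element is trivial on a given interval of times.
\end{lemma}

\begin{proof}
On each set of a finite partition from $\cT$, an element has the form $mk$, where $k\in L$ and $m$ is a product of conjugates of the $\mu_i^{\pm1}$ by constants. Where $m_i\le M$, a marker takes finitely many values, so after refining the partition it can be absorbed in the constants.

Where $m_i>M$, the marker is supported in $J_ix_0^{m_i(n)}$, just to the left of $d$. An element of $L$ either moves $d$ or agrees with a power of $x_0$ on its left side. So for large $M$ we can collect terms so that $m$ is a product of powers of conjugates of markers on disjoint intervals. Each of these intervals is fixed pointwise by $k$, or is moved off itself in a direction independent of $n$. Then $mk\vee1=m'(k\vee1)$, where $m'$ retains the factors whose intervals are moved up, and the positive factors whose intervals are fixed. Also $mk=1$ only if $k$ and all the factors are trivial. Lemma \ref{time} completes the proof.
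\end{proof}

For large $M$ the intervals in this proof avoid $T$ and any given finite subset of $\Delta$. Now put
\[
\Gamma=\Z\times\bigl((\Z\times\Delta^*)+\infty\bigr),\qquad\Delta^*=(-\infty)+\Delta+(+\infty).
\]
A letter $(n,n',\ga)$ lies in the {\it sheet} $n$ and the {\it slice} $(n,n')$, at {\it position} $\ga$. Let $t$ add $1$ to $n$. Let $f\in\cM$ act by $f(n)$ on the slice $(n,0)$ for each $n$. On the sheet $-1$ only, let $t'$ add $1$ to $n'$, and let $x'_V$ act by $x$ on the slices with $n'\in V$, where $V\in\cT$. Let $K$ be generated by the $\langle t\rangle$-conjugates of $\cM$, $t'$ and the $x'_V$.

Thus $K$ consists of the maps that preserve all sheets, agree with a member of $\cM$ on almost all of them, and on each of the others agree, outside finitely many slices, with a translate of a member of $\langle t',x'_V:V\in\cT\rangle$; on those slices they act by arbitrary elements of $L$. By Lemmas \ref{time} and \ref{marker}, (D1) holds.

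Let $\cB$ consist of the finite unions of singletons and sets of the forms
\[
V\times\{0\}\times\{\ga\},\qquad\{(n,n')\}\times T',\qquad\{(n,n',\ga_{h(n')+i}):n'\in V\cap\N\},
\]
where $V\in\cT$, $\ga\in\Delta$, $i\in\Z$, and $T'$ is an initial or final segment of $T$. For $\cB^+$, allow also the sets $V\times\{0\}\times T'$. Put $\lambda(n,0,\ga)=\ell_n$ for $n\ge0$ and $\ga\in T$, and $\lambda=1$ elsewhere. Every element of $L$ agrees with a power of $x$ near each end of $\Delta$, so it changes $T$ by a finite set. With the remark after Lemma \ref{marker}, this gives (D2) and (D3).

Let $K_\infty$ consist of the $k\in A(\R)$ that are trivial near $-\infty$, are on bounded intervals piecewise composites of integer translations and the piecewise maps defining $L$, and satisfy
\[
(y+2^a)k=yk+2^b\quad\text{for some $a,b\in\N$ and all large }y.
\]
Near $+\infty$ such a map is periodic if $a=b$, and moves all points in one direction otherwise. So $K_\infty$ is a decidable $\ell$-subgroup of $A(\Delta_\infty)$, where $\Delta_\infty=\Z\cup(\Z+\Delta)$. Finally, given a decidable representation $G\le A(\Gamma_G)$, put
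\[
\Gamma'=(\Gamma_G\times\Q)+\Delta_\infty,\qquad K'=G\times K_\infty.
\]
Let $P_0$ be the group given by Proposition \ref{P0} for these data, and let $S=S(P_0)$. Note that $G$ is an $\ell$-subgroup of $P_0$.

\section{Forcing the relations.}

Let $\xi$ be the left end of the cone of the last letter of the sheet $-1$, and $\eta$ the left end of $[\ot''']$. Their left sides are cut sides. They lie in different orbits, by Proposition \ref{P0}(a).

The {\it core} of a slice is the interval between the cones of its two letters $\pm\infty$. Let $c$ agree with $\tau$ on the core of the slice $(-1,0)$, which it maps onto that of $(0,0)$. Let it map the standard interval between the cores of $(-1,0)$ and $(-1,1)$ onto that between the cores of $(0,0)$ and $(1,0)$, by a finitary map. Continue up to $\xi$ by the rule $t'c=c\tau$, and use finitary maps on the two remaining intervals. By Lemma \ref{std} we may suppose that $c$ commutes with $\alpha$. Replacing the last two maps by their joins with $1$, we have $c\ge1$.

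Section 3 applies, with $s=t'$. Put $P_1=\langle P_0,c\rangle$. From now on ``time $n$'' refers to the slice $(n,0)$.

For $n\ge0$, $c$ carries the core of the slice $(-1,n)$ to that of $(n,0)$, with section $\iota(\widehat{g(n)})$ at the positions in $T$. For $v\in S$ and $V\in\cT$ with $V\subseteq\N$, let $b(v,V)$ be the conjugate by $c$ of the lamp with value $v$ on $\{(-1,n,\ga_{h(n)}):n\in V\}$. At time $n\in V$ it is the lamp with value $v^{\widehat{g(n)}}$ at position $\ga_{h(n)}$. By (M1) and Proposition \ref{P0}(c),
\begin{equation}\label{over}
b(v,V)=v_{V\times\{0\}\times\{\ga_0\}}\qquad\text{if $h=0$ on $V$.}
\end{equation}
Put $\tau_1=x^{\ep}\tau$, where $x^\ep\in\cM$ has the value $x^{\ep(n)}$ at each time $n\geq0$. Then $b(v,V)^{\tau_1}=b(v,V+1)$.

\begin{lemma}\label{P1}
$P_1$ is closed and effective, and is finitely presented over $P_0$.
\end{lemma}

\begin{proof}
We work with left germs at $\eta$, and so ignore finitely many times. By Proposition \ref{P0}(a), $M_\eta=A\rtimes\langle\tau\rangle$, where $A$ is generated by $\cM$ and lamps at fixed positions. Also $M_\xi^{\,c}=\Lambda\rtimes Z$, where $\Lambda$ is generated by the $b(v,V)^{x^i}$, and $Z$ by $\tau$ and the $x|V$. The group $Z$ lies in $M_\eta$ too, and is finitely generated by Lemma \ref{time}.

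Let $\tilde E$ be $M_\eta*_ZM_\xi^{\,c}$ with the following true relations added.

(1) The relations (\ref{over}). Finitely many suffice, since $\{h=0\}$ is a finite union of sets $Y_\kappa$. Conjugating by powers of $\tau_1$ and $x$, and using (M2), we find that every element of $\Lambda$ supported at times where $h$ is bounded lies in $A$.

(2) The relations $[b(S,\N),F]=1$, for the following finitely generated $F\le M_\eta$. Choose $x_1\in L$ trivial below $\ga_{-1}$ and equal to $x$ from $\ga_0$ on, and put $\tau_2=x_1^{\ep}\tau$. Let $F$ be generated by $\tau_1,\tau_2$ and the restrictions, to the sets $Q_q$ and $Y_\kappa$, of the markers, of generators of $L[0,\ga_{-1}]$, and of generators of the lamps at position $\ga_{-2}$.

For each $m$, say that $a\in A$ is {\it low} if it is supported at times with $h\ge m$ and positions below $\ga_{m-1}$. We claim that $F$ contains all low elements. Conjugation by $\tau_2$ maps the elements supported at times $V$ and positions below $\ga_{-1}$ onto those for $V+1$. By Lemma \ref{time}, $F$ therefore contains all elements supported below $\ga_{-1}$. By (M2), a low element is a product of two that are conjugated into these by $\tau_1^{\pm m}$. This proves the claim.

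If $f\ge0$ is a $\cT$-step function of time and $a$ is low, then $x^fax^{-f}$ is low. So in $\tilde E$ the group $b(S,\N)^{x^f}$ centralises the low elements. In $M_\xi^{\,c}$ we have
\[
[b(v,\N),b(v',\N)^{x|(\N\setminus V)}]=b([v,v'],V),
\]
and $S$ is perfect. So every $b(v,V)$ centralises them.

Let $a\in A$ be supported below $\ga_p$, with $p\geq0$, and let $h>p$ on $V$. Take $f=0$ on $V$ and $f=p+1$ elsewhere. Then $x^fax^{-f}$ is a product of two low elements, and $x^f$ commutes with $b(v,V)$. Hence $[b(v,V),a]=1$ in $\tilde E$.

Every element of $M_\eta$ is the product of such an $a$ and an element of $Z$. Every element of $\Lambda$ is the product of its parts on $\{h\le M\}$ and $\{h>M\}$. The first lies in $A$, and for large $M$ the second commutes with $a$. Therefore $\tilde E=M_\eta\Lambda$. Suppose that $au$ is trivial in $E$, with $a\in M_\eta$ and $u\in\Lambda$. Then $a\in A$, and the lamps of $a$ occupy finitely many positions. So $u$ is trivial where $h$ is large, and $u\in A$ in $\tilde E$. Thus $au=1$ in $\tilde E$, and $\tilde E=E$. Proposition \ref{germ} now applies.

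It remains to compute joins in $E$. Elements with non-zero exponent of $\tau$ are comparable with $1$. Consider $ua$ with $u\in\Lambda$, $a\in A$. On $\{h\le M\}$ it lies in $A$. For large $M$, split $\{h>M\}$ into sets on which $a$ acts as a fixed power $x^i$ near the support of $u$. There the join with $1$ is $u'(a\vee1)$, where $u'$ is $u$, $u\vee1$ or $1$ according as $i$ is positive, zero or negative. All the bounds used are computable, so $P_1$ is closed and effective.
\end{proof}

\begin{lemma}\label{force}
For some cone $[u]$ with ends in $D$, the inclusion $P_0[[u]]\to P_1$ factors through a finitely presented group.
\end{lemma}

\begin{proof}
We work in a finitely presented group $\tilde Q$ mapping to $P_1$, to which we may add finitely many generators and true relations. Let $J_0$ be the standard interval spanned by the slice $(0,0)$. Let $\tilde A\le\tilde Q$ be generated by lifts of a finite generating set of $P_0[J_0]$. By Lemma \ref{comm} we may assume that $[\tilde A,\tilde A^{\tau_1^n}]=1$ for $n\ne0$. For $f\in\tilde Q$ and $w\in\tilde A$, say that {\it $f$ acts as $w$ at time $n$} if
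\[
(y^{\tau_1^n})^f=(y^w)^{\tau_1^n}\quad\text{for all }y\in\tilde A.
\]
This is compatible with products and inverses.

On one slice, $L$ and the lamps at single positions generate the restricted wreath product $H=S\wr_\Delta L$, which is finitely generated. By Lemma \ref{simple} and perfectness, $H_c=S\wr_\Delta L_c$ is the normal closure in $H$ of any non-trivial element of $L_c$. Fix such an element $a$. Let $\cF$ be the finite set consisting of the constants $k|\N$ for generators $k$ of $H$, the elements $a|Q_q$, and the three markers. For $f\in\cF$ let $f[n]\in\tilde A$ be the evident word for its value at time $n$: $k$; $a$ or $1$; or $e_i^{x_0^{m_i(n)}}$. For a word $W$ in $\cF$, define $W[n]$ by substitution.
\medskip

{\it Step 1: tests.} Choose $e_i'\in L[J_i]$ not commuting with $e_i$. Consider the commutator of $\mu_i$ with the constant $(e_i')^{x_0^l}$. By Lemma \ref{comm}, applied in $L$, finitely many relations make its value at time $n$ trivial whenever $m_i(n)\ne l$. When $m_i(n)=l$ the value is a fixed non-trivial element of $L_c$. A product of conjugates by constants turns this value into $a$.

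Words with values in $\{1,a\}$ can be negated, by $W\mapsto(a|\N)W^{-1}$. They can be conjoined, by taking $[W,W'^{\,k}]$ with $[a,a^k]\ne1$ and converting back to $a$. So for each value $\sigma$ and each $k\in H_c$ there is a word $k_\sigma$ in $\cF$ for which finitely many relations give
\[
k_\sigma[n]=k\ \text{ if }\sigma_n=\sigma,\qquad k_\sigma[n]=1\ \text{ otherwise.}
\]

{\it Step 2: the run.} Let $E_n\in\tilde A$ be the product of $x^{\ep(n)}$ and the lamp with value $\hat\ell_n$ on $T$. It describes how $\tau_1$ maps the slice at time $n$ to the next, and depends only on $\sigma_n$; we also write it $E_{\sigma_n}$. For each $f\in\cF$ there is a word $W_f$ in $\cF$ such that finitely many relations give
\[
W_f[n]=E_n\,f[n+1]\,E_n^{-1}\qquad(n\ge0).
\]
For a constant $k$, take $(k|\N)\prod_\sigma[k,E_\sigma^{-1}]_\sigma$; these commutators lie in $H_c$. For $a|Q_q$, take the product of the $(E_\sigma aE_\sigma^{-1})_\sigma$ over those $\sigma$ followed by the state $q$. For $\mu_i$, take its conjugate by $\prod_\sigma(y(\sigma))_\sigma$, where $y(\sigma)\in H_c$ agrees with $x_0^{\ep_i}E_\sigma^{-1}$ on the support of $x_0$. In the last case we need only impose the effect of $y(\sigma)$ on $e_i$ and $x_0$.

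Now impose the true relations $f=f[0]\,W_f^{\,\tau_1}$ for $f\in\cF$. With $D_n=E_0\cdots E_{n-1}$, induction on $n$ shows that every word $W$ in $\cF$ acts as $D_nW[n]D_n^{-1}$ at time $n$.
\medskip

{\it Step 3: the output.} For $v\in\hat X$ let $v_0\in\tilde A$ represent the lamp with value $v$ at position $\ga_0$, and let $\tilde A_0$ be generated by these six elements. Impose $b(v,\N)=v_0\,b(v,\N)^{\tau_1}$. Then $b(v,\N)$ acts as $v_0$ at every time. By (\ref{over}) we may also impose
\[
\bigl[\,b(v,\N)(v_0|\N)^{-1},\ (v'_0)_\sigma\bigr]=1
\]
for $v,v'\in\hat X$ and those $\sigma$ in which $h=0$.

The lamps on $T$ commute with $x$, and act on $\tilde A_0$ as the corresponding $v_0$ do; impose this also. If $h(n)=0$, then $D_n$ acts on $\tilde A_0$ as the word $g=g(n)$ in the $v_0$. Hence $[v_0gv_0^{-1}g^{-1},gv'_0g^{-1}]$ is central in $\tilde A$ for all $v,v'$. So $g$ lies in the third term $Z_3(\tilde A_0)$ of the upper central series.

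Let $Y\subseteq\tilde A$ represent the copy of $X$ in the cone $[(0,0,\ga_0)\,0_\alpha]$. The $v_0$ act on $Y$ by conjugation as the corresponding members of $Y$ do; impose this. Then $g(n)$, evaluated at $Y$, lies in $Z_4(\langle Y\rangle)$. By (M1), so does every word of $R$. Replace $Y$ by $\mathbf w(Y)$, with $\mathbf w$ as in Proposition \ref{P0}(c). Now $Y$ represents the copy of $X$ in a cone, and
\begin{equation}\label{centre}
r(Y)\in Z_i(\langle Y\rangle)\quad\text{for every relator $r$ of }P_0,
\end{equation}
with $i=4$.
\medskip

{\it Step 4: removing the centre.} Suppose that (\ref{centre}) holds with $i\ge1$. Take words in $X$ for the tuple $\theta(X)$, for the copy of $X$ in $[0_\theta]$, and for $s_\theta$. Let $(y_k)$, $(z_k)$ and $s$ be their values at $Y$. Impose the true relations $y_k=z_ky_k^{\,s}$ and $[z_k,y_l^{\,s}]=1$. Then $r(z)=r(y)\,(r(y)^{s})^{-1}$ for every word $r$. If $r$ is a relator, $r(y)\in Z_i(\langle Y\rangle)$, so $r(z)\in Z_{i-1}(\langle Y\rangle)$. Thus (\ref{centre}) holds for $(z_k)$ with $i-1$ in place of $i$. Four such steps give a homomorphism $P_0\to\tilde Q$ lifting the copy map into a cone whose last letter is $0_\theta$.
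\end{proof}

\section{The proof of Theorem \ref{C}}

It remains to prove (i)$\Rightarrow$(ii). We have $G\le P_0\le P_1$, and we adjoin one more germ to kill the abelianisation.

Let $c_1$ have section $c$ at each letter $n\in\N\subseteq\Delta_\infty$. It commutes with $\alpha$. Choose $t_1,\delta\in K_\infty$ such that, for $y\ge0$ and $n\in\N$,
\[
yt_1=y+1,\qquad n\delta=2n,\qquad(y+1)\delta=y\delta+2.
\]
If $c_0$ is the copy of $c$ in the cone of $0\in\Delta_\infty$, then
\begin{equation}\label{kill}
c_1=c_0\,c_1^{\,t_1},\qquad c_1=c_1^{\,\delta}\,c_1^{\,\delta t_1}.
\end{equation}
Section 3 applies to $P_1$ and $c_1$, with $s=t_1$ and with $\xi=\eta$ the left end of $[\rt]$. Put $P_2=\langle P_1,c_1\rangle$.

\begin{lemma}\label{P2}
$P_2$ is closed and effective, and is finitely presented over $P_1$.
\end{lemma}

\begin{proof}
The germ group $M$ of $P_1$ at this side is that of $K_\infty$ at $+\infty$. Let $M_0$ be the subgroup of germs of period $1$, and $M_i=M_0^{\,\delta^i}$. Then $M=(\bigcup M_i)\rtimes\langle\delta\rangle$. The group $M_0$ is doubly transitive on $\Delta_\infty/\Z$, with finitely generated point stabiliser $L\times\Z$.

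Impose on $M*\langle c_1\rangle$ that $c_1$ commutes with the stabiliser of the class $\Z$ and with one conjugate $c_1^{\,k}$, where $k\in M_0$ moves that class. Impose also the second relation of (\ref{kill}). Then $\langle c_1,M_0\rangle$ is the permutational wreath product of $\Z$ by $M_0$, and embeds in $E$. Its conjugates by $\delta^i$ form an ascending chain, whose union is normal with quotient $\langle\delta\rangle$. So these relations define $E$, and Proposition \ref{germ} applies.

An element with non-zero exponent of $\delta$ is comparable with $1$. Each of the wreath products is closed under joins, since $c\ge1$, and the joins are computable.
\end{proof}

Put $S_2=S(P_2)$. It is an $\ell$-group with soluble word problem, and $G$ is $\ell$-embedded in it.
\medskip

{\it $S_2$ is simple.} Let $\chi$ send $f\in P_2$ to the class in $S_2/S_2'$ of its copy in a fixed cone with ends in $D$. By Lemma \ref{simple}, $\chi$ is onto. It kills $P_0$, because $S(P_0)$ is perfect. Write $c$ as the product of an element trivial near $0$ and $1$ and a finitary element. The first factor is conjugate to its copy in any cone, so $\chi(c)=\chi(c_0)$. The first relation of (\ref{kill}) shows that $\chi$ kills $c_0$, and the second that it kills $c_1$. So $S_2$ is perfect, and it is simple by Lemma \ref{simple}.
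\medskip

{\it $S_2$ is finitely presented.} It acts transitively on the orbit of $0$ in $\R/\langle\zeta\rangle$, with finitely many orbits on triples. The stabiliser of a point is an extension of $P_2$ by $\Z$. The stabiliser of two points is an extension of $P_2\times P_2$ by a cyclic group. As $P_2$ is finitely generated, Lemma \ref{brown} shows that $S_2$ is finitely presented over $\hat P_2$. By Lemmas \ref{P2} and \ref{P1}, it is finitely presented over $\hat P_0$.

Apply Lemma \ref{brown} again, to $P_0$ acting on $D$. The stabiliser of $d\in D$ is $P_0[0,d]\times P_0[d,1]$. So $S_2$ is finitely presented over the two finitely generated subgroups $\hat P_0[0,d]$ and $\hat P_0[d,1]$. Each is conjugate, by a finitary element of $S_2$, to the copy of $P_0$ in the cone of Lemma \ref{force}. Hence both inclusions factor through finitely presented groups, and $S_2$ is finitely presented by Lemma \ref{factor}.

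This proves Theorem \ref{C}. Theorem \ref{B} is the case $G=\Z$. \qed

\end{document}
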